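\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\FI}{\mathrm{FI}}
\newcommand{\OI}{\mathrm{OI}}
\newcommand{\VI}{\mathrm{VI}}
\newcommand{\FS}{\mathrm{FS}^{\mathrm{op}}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bx}{\mathbf{x}}

\begin{document}

\title[Finite regularity in arbitrary characteristic]{A regularity theorem for EI categories and its applications in representation stability}
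\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The categories studied in representation stability have graded algebras whose degree 0 parts are sums of group algebras, and these are in general not semisimple. We prove that every finitely generated module over $\FI_d$, over $\FS$, or over $\VI(R)$ for a finite commutative local ring $R$ has finite Castelnuovo--Mumford regularity. The coefficients may be any commutative noetherian ring, so the result includes $\VI$-modules in the describing characteristic. As applications, we bound the projective resolutions of finitely generated generic representations of finite fields by a linear function of slope one, and we show that Poincar\'e series of $\FI_d$-modules are rational over every field.
\end{abstract}

\maketitle

\section{Introduction}

Castelnuovo--Mumford regularity measures how far a resolution is from being linear. In representation stability it is applied to modules over infinite EI categories. The first example is the category $\FI$ of finite sets and injections. Other basic examples are the category $\FI_d$ of injections with $d$-coloured complements, the opposite $\FS$ of the category of finite sets and surjections, and the category $\VI(R)$ of free modules over a finite ring $R$ and split injections. Sam and Snowden \cite{SS2} and Putman and Sam \cite{PS} proved that modules over these categories are locally noetherian. Thus all syzygies of a finitely generated module are finitely generated, but nothing follows about the growth of the degrees of their generators. The behaviour of minimal resolutions and Poincar\'e series is among the open problems in \cite[\S 11]{SS2}. The basic question is the following.

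\medskip
\textbf{Does every finitely generated module have finite regularity?}
\medskip

Several cases are known. For $\FI$ the answer is positive, by Sam and Snowden \cite{SS1} in characteristic 0 and by Church and Ellenberg \cite{CE} in general. Gan and Li \cite{GL3} treated its ordered version $\OI$. For $\FI_d$ with $d\geqslant 2$ there is a proof in characteristic 0 \cite{SS3}, which relies on Schur--Weyl duality. For $\VI(\Fq)$, finite regularity is due to Nagpal \cite{Na} and explicit bounds to Gan and Li \cite{GL2}. Both papers require $q$ to be invertible in the coefficient ring, and their method cannot do without this. It rests on a shift theorem which forces dimensions to be eventually polynomial in $q^n$, whereas the tautological module $V\mapsto V$ has dimension $n$. To our knowledge the question has remained open for $\VI(\Fq)$ in the describing characteristic, for $\VI(R)$ when $R$ is not a field, for $\FI_d$ in positive characteristic, and for $\FS$ in every characteristic. We answer it in all these cases, with $R$ local.

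\begin{theorem}\label{main}
Let $k$ be a commutative noetherian ring. Let $\C$ be $\FI_d$, or $\FS$, or $\VI(R)$ for a finite commutative local ring $R$. Then every finitely generated $\C$-module $M$ over $k$ has finite regularity. Moreover, for every integer $r\geqslant\reg M$:
\begin{enumerate}
\item $M$ has a resolution by finitely generated free modules whose $i$-th term is generated in degrees at most $r+i$;
\item the $i$-th homology of the truncation $M_{\geqslant r}$ is concentrated in degree $r+i$.
\end{enumerate}
\end{theorem}

Our starting point is an idea from Li's generalized Koszul theory \cite{Li}. Linearity of a resolution makes sense over a non-semisimple degree 0 part. For a directed category it can be tested on a subcategory from which the endomorphisms have been removed \cite[Theorems 3.2.5 and 3.2.6]{Li}. Gan and Li \cite{GL1} later showed that $\FI_d$, $\FS$ and $\VI(\Fq)$ are Koszul in characteristic 0. We remove the automorphisms by keeping one morphism from each orbit. This does not change the homology of any module, and it makes the characteristic irrelevant.

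Once the automorphisms are gone, the Gr\"obner methods of \cite{PS,SS2} are available, and morphisms become words. We apply two filtrations to the complex computing homology, one by leading terms and one by normal forms of flags. For a local ring both are defined by reduction modulo powers of the radical. What remains is a complex of ordered partitions whose coefficients are determined by the presence of finitely many subwords. We bound its homology by reading a word from left to right. This last step is a decision tree argument in the spirit of Forman \cite{Fo}, and it uses automata of the ordered kind which appear in \cite{SS2} in the study of Hilbert series. Related results on subword order and on sums of monomial ideals are in \cite{Bj,KM}. No proof below depends on the results of \cite{Li}.

We then turn to generic representations, that is, functors from finite-dimensional $\Fq$-vector spaces to $k$-modules \cite{Ku}. Let $Q_m=k[\Hom(\Fq^m,-)]$. The Lannes--Schwartz conjecture, proved in \cite{PS,SS2}, says that a finitely generated functor has a resolution by finite sums of the $Q_m$. We obtain a quantitative form of it.

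\begin{theorem}\label{generic}
For every finitely generated generic representation $F$ there is an integer $r$ with the following properties.
\begin{enumerate}
\item $F$ has a projective resolution whose $i$-th term is a finite direct sum of functors $Q_m$ with $m\leqslant r+i$.
\item For every generic representation $G$ and all $n\geqslant r+i+1$, evaluation gives an isomorphism
\[
\Ext^i(F,G)\cong \Ext^i_{k[M_n(\Fq)]}\bigl(F(\Fq^n),G(\Fq^n)\bigr),
\]
where $M_n(\Fq)$ is the multiplicative monoid of $n\times n$ matrices.
\end{enumerate}
\end{theorem}

For $\FI_d$ we can also control the sizes of the homology groups.

\begin{theorem}\label{poincare}
Let $k$ be any field and $M$ a finitely generated $\FI_d$-module. Then the Poincar\'e series $\sum_{i,n}\dim_k H_i(M)(n)\,s^it^n$ is a rational function.
\end{theorem}

Two limits of the method should be mentioned. Our bound on $\reg M$ is expressed in terms of a Gr\"obner basis, and not just the degrees of generators and relations as in \cite{CE}. Also, we do not treat the category $\mathrm{VIC}$ of \cite{PS}, for which bounds exponential in $i$ are known in characteristic 0 \cite{MW}.

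The paper is arranged as follows. Section 2 contains preliminaries. In Section 3 we introduce word categories and prove the regularity theorem for them. It is applied to categories of finite sets in Section 4, and to categories of free modules in Section 5.

We use the following notation. The ring $k$ is commutative and noetherian, and $[n]=\{1,\ldots,n\}$. Morphisms are composed from right to left. A word $w=w_1\cdots w_n$ has length $|w|=n$. For $Y\subseteq[n]$ we write $w_Y$ for the word formed by the letters in the positions $Y$, and such words are the \emph{subwords} of $w$. We put $\sup\emptyset=-\infty$.

\section{Preliminaries}

In this section we define regularity and describe a complex computing homology. The material is standard, but we include the short proofs.

\medskip
\textbf{Convention.} The objects of $\C$ are the non-negative integers. Each set $\C(m,n)$ is finite, and it is empty if $m>n$. Every morphism is a monomorphism.
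\medskip

It follows that each $\C(n,n)$ is a group. A \emph{$\C$-module} is a functor from $\C$ to $k$-modules. Let $P_a=k[\C(a,-)]$. A module is \emph{free} if it is a direct sum of modules $P_a$, and \emph{finitely generated} if it is a quotient of a finite such sum. Define
\[
H_0(M)(n)=M(n)\Big/\sum_{m<n}\ \sum_{f\in\C(m,n)}f\,M(m),
\]
and let $H_i$ be the left derived functors of $H_0$. If $A$ is the category algebra and $A_0$ is its degree 0 part, then $H_i=\Tor_i^A(A_0,-)$. The \emph{regularity} of $M$ is
\[
\reg M=\sup\{\,n-i\mid H_i(M)(n)\neq0\,\}.
\]
For example, $\reg P_a=a$ if $k\neq0$.

A \emph{subobject} $x$ of $n$ is an orbit of $\C(m,m)$ acting on $\C(m,n)$ by precomposition, and its \emph{rank} is $|x|=m$. We write $[f]$ for the orbit of $f$. Choose a representative $\varphi_x$ of each subobject, taking the identity for the subobject $\hat1$ of rank $n$. Write $x\leqslant y$ if $\varphi_x=\varphi_y\varphi_{yx}$ for some morphism $\varphi_{yx}$, which is then unique. The subobjects of $n$ form a finite poset $L_n$ with maximum $\hat1$, and $x<y$ implies $|x|<|y|$.

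A module $M$ gives a representation of $L_n$, with $M(x)=M(|x|)$ and maps induced by the $\varphi_{yx}$. Define a complex by
\[
B_i(M)(n)=\bigoplus_{x_0<\cdots<x_i=\hat1}M(x_0),\qquad d=\sum_{j=0}^{i-1}(-1)^jd_j .
\]
Here $d_j$ deletes $x_j$, and $d_0$ also applies the map $M(x_0)\to M(x_1)$.

\begin{lemma}\label{bar}
The $i$-th homology of $B(M)(n)$ is $H_i(M)(n)$.
\end{lemma}

\begin{proof}
The functor $M\mapsto B(M)(n)$ is exact and commutes with direct sums, and its homology in degree 0 is $H_0(M)(n)$. So it suffices to show that $B(P_a)(n)$ has no higher homology.

Composition with $\varphi_x$ identifies the basis of $P_a(x)$ with the set of $f\in\C(a,n)$ such that $[f]\leqslant x$. Hence $B(P_a)(n)$ is the direct sum, over $f\in\C(a,n)$, of the complexes spanned by the chains with $x_0\geqslant[f]$. If $[f]=\hat1$, this summand is concentrated in degree 0. Otherwise it is contractible: a contracting homotopy places $[f]$ in front of a chain if $x_0\neq[f]$, and is zero if $x_0=[f]$.
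\end{proof}

Thus homology depends only on the restrictions of $M$ to the posets $L_n$, in which no automorphisms are left.

\begin{lemma}\label{ses}
\begin{enumerate}
\item For an exact sequence $0\to L\to M\to N\to0$ we have
\begin{gather*}
\reg M\leqslant\max(\reg L,\reg N),\qquad \reg N\leqslant\max(\reg M,\reg L-1),\\
\reg L\leqslant\max(\reg M,\reg N+1).
\end{gather*}
\item Suppose that $\reg M\leqslant r$ and that each $M(n)$ is a finitely generated $k$-module. Then $M$ has a resolution whose $i$-th term is a finite sum of modules $P_a$ with $a\leqslant r+i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) follows from the long exact sequence. In (2) we have $H_0(M)(n)=0$ for $n>r$, so by induction on $n$ the module $M$ is generated in degrees at most $r$. Choose a surjection onto $M$ from a finite sum of modules $P_a$ with $a\leqslant r$. Its kernel has finitely generated values, and has regularity at most $r+1$ by (1). Now repeat the argument.
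\end{proof}

\section{A regularity theorem}

We first bound the homology of certain complexes of ordered partitions. Next we study an order on words. In the last subsection these are combined to prove finite regularity for a class of categories.

\subsection{Complexes of ordered partitions}

Let $\Gamma$ be a directed graph without loops on a finite set $E$. A \emph{source} is a vertex at which no arrow ends. A \emph{$\Gamma$-partition} of length $i$ is a sequence $\beta=(B_0;B_1,\ldots,B_i)$ of disjoint sets with union $E$ such that:
\begin{itemize}
\item $B_1,\ldots,B_i$ are nonempty, while $B_0$ may be empty;
\item every arrow starting in $B_j$ ends in some $B_l$ with $l>j$.
\end{itemize}
The sets $B_j$ are called \emph{layers}. The first nonempty layer consists of sources.

Let $S$ be a set of sources. Let $N=(N(Y))_{Y\subseteq S}$ be a family of submodules of a fixed $k$-module, with $N(Y)\subseteq N(Y')$ for $Y\subseteq Y'$. Call a $\Gamma$-partition \emph{admissible} if $B_0\subseteq S$. Define
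\[
C_i(\Gamma,S,N)=\bigoplus_{\beta\text{ admissible of length }i}N(B_0),\qquad d=\sum_{j=0}^{i-1}(-1)^jd_j .
\]
Here $d_j$ merges $B_j$ with $B_{j+1}$ and acts on coefficients by inclusion. It is zero if the result is not an admissible $\Gamma$-partition. Further merging cannot repair such a failure, so $d^2=0$.

For $p\in S$, the partitions with $p\in B_0$ span a subcomplex. This gives an exact sequence
\begin{equation}\label{split}
0\to C(\Gamma\setminus p,\,S\setminus p,\,N^p)\to C(\Gamma,S,N)\to C(\Gamma,\,S\setminus p,\,N)\to0,
\end{equation}
where $N^p(Y)=N(Y\cup p)$.

\begin{lemma}\label{acyclic}
Suppose that $p\in S$ and $N(Y\cup p)=N(Y)$ for all $Y\subseteq S\setminus p$. Then $C(\Gamma,S,N)$ is acyclic.
\end{lemma}

\begin{proof}
Given $\beta$, form $\beta'$ by deleting $p$, and also deleting its layer if that layer is $B_j=\{p\}$ with $j\geqslant1$. A nonzero map $d_j$ either preserves $\beta'$ or shortens it. It preserves $\beta'$ exactly when it merges such a layer $\{p\}$ with a neighbour. Filter the complex by the length of $\beta'$. The associated graded complex is a direct sum over the possible $\beta'=(B'_0;B'_1,\ldots,B'_h)$.

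Fix $\beta'$. Let $r$ be the least index such that an arrow from $p$ ends in $B'_r$, and put $r=h+1$ if there is no arrow from $p$. We have $r\geqslant1$, since $B'_0$ consists of sources. As $p$ is a source, the admissible partitions lying over $\beta'$ are the following, for $0\leqslant l<r$:
\begin{itemize}
\item $c_l$, in which $p$ is added to $B'_l$;
\item $s_l$, in which a layer $\{p\}$ is inserted directly after $B'_l$.
\end{itemize}
By hypothesis all of them have coefficient module $N(B'_0)$. In the graded complex $d(s_l)=\pm c_l\pm c_{l+1}$, where $c_r=0$. This is a triangular matrix with units on the diagonal, so each summand is acyclic.
\end{proof}

\begin{lemma}\label{top}
The homology of $C(\Gamma,\emptyset,N)$ is concentrated in degree $|E|$.
\end{lemma}

\begin{proof}
We use induction on $|E|$, the case $E=\emptyset$ being clear. If $E\neq\emptyset$ and $\Gamma$ has no source, the complex is zero. Otherwise choose a source $p$, and put $S=\{p\}$ and $N(\{p\})=N(\emptyset)$. The middle term of \eqref{split} is acyclic by Lemma \ref{acyclic}. Therefore $H_i(C(\Gamma,\emptyset,N))\cong H_{i-1}(C(\Gamma\setminus p,\emptyset,N))$.
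\end{proof}

The next proposition gives the main estimate. Its bound involves neither the word $w$ nor the graph.

\begin{proposition}\label{estimate}
Let $w$ be a word of length $n$, and let $P$ and $E$ be disjoint subsets of $[n]$. Let $\Gamma$ be a directed graph without loops on $E$, and $S$ a set of sources. Given words $u_1,\ldots,u_s$ and elements $c_1,\ldots,c_s\in k$, let $N(Y)$ be the ideal generated by those $c_j$ for which $u_j$ is a subword of $w_{P\cup Y}$. Then
\[
H_i(C(\Gamma,S,N))=0\qquad\text{for } i<|E|-\sum_{j=1}^s|u_j| .
\]
\end{proposition}

\begin{proof}
If $S\neq\emptyset$, let $p=\min S$, and let $m_j$ be the length of the longest prefix of $u_j$ which is a subword of $w_{P\cap[p-1]}$. Put $\rho(P,S)=\sum_j(|u_j|-m_j)$, and put $\rho(P,\emptyset)=0$. We prove by induction on $|S|$ that the homology vanishes for $i<|E|-\rho(P,S)$. For $S=\emptyset$ this is Lemma \ref{top}. Now let $S\neq\emptyset$.

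Suppose first that there is no $j$ for which $m_j<|u_j|$ and the $(m_j+1)$-th letter of $u_j$ is $w_p$. Whether $u_j$ is a subword of a given word is decided by matching each of its letters in turn as early as possible. Let $Y\subseteq S\setminus p$, so that all elements of $Y$ exceed $p$. In $w_{P\cup Y\cup p}$ the procedure matches exactly $m_j$ letters before position $p$, and then skips $p$. Hence $N(Y\cup p)=N(Y)$, and the complex is acyclic by Lemma \ref{acyclic}.

In the remaining case $\rho(P,S)\geqslant 1$, and adding $p$ to $P$ lengthens at least one matched prefix. Thus
\[
\rho(P\cup p,\,S\setminus p)\leqslant\rho(P,S)-1,\qquad \rho(P,\,S\setminus p)\leqslant\rho(P,S).
\]
The left term of \eqref{split} is the complex attached to $(P\cup p,\,E\setminus p,\,S\setminus p)$, and the right term is attached to $(P,\,E,\,S\setminus p)$. By induction both have zero homology for $i<|E|-\rho(P,S)$. The same then holds for the middle term.
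\end{proof}

\subsection{An order on words}

Let $\Sigma$ be a finite alphabet with a \emph{closure operator}. This is an inclusion-preserving map $T\mapsto\langle T\rangle$ on subsets of $\Sigma$ such that $T\subseteq\langle T\rangle=\langle\langle T\rangle\rangle$. A position $p$ of a word $w$ is \emph{new} if $w_p\notin\langle w_1,\ldots,w_{p-1}\rangle$. Let $P(w)$ be the set of new positions, and define
\[
u\preccurlyeq w\quad\Longleftrightarrow\quad u=w_Y\text{ for some }Y\supseteq P(w).
\]

The \emph{decorated word} $\widehat w$ has $p$-th letter $(w_p,\langle w_1,\ldots,w_{p-1}\rangle)$, and is again a word over a finite alphabet. Whether a position is new can be read from its decorated letter. The \emph{type} of $w$ is the word $\widehat w_{P(w)}$. Letters in new positions are distinct, so there are finitely many types.

\begin{lemma}\label{words}
\begin{enumerate}
\item If $Y\supseteq P(w)$, then the decorated word of $w_Y$ is $\widehat w_Y$, and $w_Y$ has the same type as $w$.
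\item We have $u\preccurlyeq w$ if and only if $u$ and $w$ have the same type and $\widehat u$ is a subword of $\widehat w$.
\item The relation $\preccurlyeq$ is a partial order, and every infinite sequence of words has an infinite weakly increasing subsequence.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction on $p$, the set $\langle w_1,\ldots,w_{p-1}\rangle$ is the closure of the letters in the new positions before $p$. So it is also the closure of the letters in the positions $Y\cap[p-1]$, for any $Y\supseteq P(w)$. This proves (1), and one implication of (2).

Conversely, let $\widehat u=\widehat w_Y$. The new positions of $u$ correspond to the elements of $Y\cap P(w)$. If the types agree, there are $|P(w)|$ of them, so $Y\supseteq P(w)$. This proves (2).

Higman's lemma \cite{Hi} says that every infinite sequence of words over a finite alphabet has an infinite subsequence in which each word is a subword of the next. Statement (3) follows from (2) by passing to words of a single type and applying this lemma to their decorated words.
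\end{proof}

\subsection{Word categories}

We now formulate the conditions on $\C$. Suppose that we are given the following data:
\begin{itemize}
\item representatives $\varphi_x$ of all subobjects;
\item for each $x\in L_n$ a set $\pi(x)\subseteq[n]$ of $|x|$ \emph{pivots}, with $\pi(x)\subseteq\pi(y)$ whenever $x\leqslant y$;
\item for each $a$ a finite alphabet $\Sigma_a$ with a closure operator;
\item for all $a$ and $n$ a total order on $\C(a,n)$ and an injection $w:\C(a,n)\to\Sigma_a^n$.
\end{itemize}
For a chain $\bx=(x_0<\cdots<x_i=\hat1)$ in $L_n$ with $x_0\geqslant z$, put $x_{-1}=z$ and
\[
\beta(\bx)=(B_0;B_1,\ldots,B_i),\qquad B_j=\pi(x_j)\setminus\pi(x_{j-1}).
\]
We call $\bx$ a \emph{flag over $z$}.

\begin{definition}
With these data, $\C$ is a \emph{word category} if the following conditions hold.

\smallskip
\textbf{(W1)} For $x\in L_n$, the map $\C(a,|x|)\to\C(a,n)$, $f\mapsto\varphi_xf$, preserves the order, and $w(\varphi_xf)_{\pi(x)}=w(f)$.

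\smallskip
\textbf{(W2)} For every morphism $f$ we have $P(w(f))=\pi([f])$.

\smallskip
\textbf{(W3)} If $f$ and $f'$ have the same source and $w(f)\preccurlyeq w(f')$, then $f'=\varphi_xf$ for some $x$.

\smallskip
\textbf{(F)} For every $z\in L_n$ there are a finite totally ordered set $\G$, a directed graph $\Gamma(g)$ without loops on $E=[n]\setminus\pi(z)$ for each $g\in\G$, and a \emph{normal form} $g(\bx)\in\G$ for each flag $\bx$ over $z$, such that:
\begin{enumerate}
\item[(a)] the map $\bx\mapsto(g(\bx),\beta(\bx))$ is a bijection onto the set of pairs $(g,\beta)$ in which $\beta$ is a $\Gamma(g)$-partition;
\item[(b)] if $\bx'$ is obtained by deleting $x_j$, where $0\leqslant j<i$, then $g(\bx')=g(\bx)$ when $\Gamma(g(\bx))$ has no arrow from $B_j$ to $B_{j+1}$, and $g(\bx')<g(\bx)$ otherwise.
\end{enumerate}
\end{definition}

Let $\C$ be a word category and $K$ a submodule of $P_a$. For $f\in\C(a,n)$, consider the elements of $K(n)$ which involve only morphisms $\leqslant f$. The coefficients of $f$ in these elements form an ideal $I_f$ of $k$. The following lemma is the Gr\"obner basis argument of \cite{SS2}.

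\begin{lemma}\label{grobner}
There are finitely many pairs $(f_j,c_j)$, with $f_j\in\C(a,n_j)$ and $c_j\in I_{f_j}$, such that every $I_f$ is generated by those $c_j$ for which $w(f_j)\preccurlyeq w(f)$.
\end{lemma}

\begin{proof}
By (W3) and (W1), $w(f)\preccurlyeq w(f')$ implies $I_f\subseteq I_{f'}$. If the lemma failed, we could therefore choose an infinite sequence $(f_j,c_j)$ with $c_j\in I_{f_j}$, in which $c_j$ is not in the ideal generated by the $c_l$ with $l<j$ and $w(f_l)\preccurlyeq w(f_j)$. By Lemma \ref{words}(3) it has a subsequence along which the words weakly increase. The elements $c_j$ of this subsequence generate a strictly increasing chain of ideals. This is impossible, since $k$ is noetherian.
\end{proof}

\begin{theorem}\label{regular}
Let $\C$ be a word category. With the notation of Lemma \ref{grobner}, every submodule $K\subseteq P_a$ satisfies
\[
\reg K\leqslant a+\sum_jn_j .
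\]
Consequently, every finitely generated $\C$-module has finite regularity.
\end{theorem}

\begin{proof}
Fix $n$. We filter the complex $B(K)(n)$ twice.

Composition with $\varphi_x$ identifies $K(x)$ with a submodule of $P_a(n)$. The maps $K(x)\to K(y)$ then become inclusions. For $f\in\C(a,n)$, the elements involving only morphisms $\leqslant f$ thus define a subcomplex of $B(K)(n)$. These subcomplexes form a finite filtration. Let $B^f$ be its graded piece at $f$.

Put $z=[f]$, $w=w(f)$, $P=\pi(z)$ and $E=[n]\setminus P$. Then $|E|=n-a$, and $P=P(w)$ by (W2). The contribution of $K(x)$ to $B^f$ is zero unless $x\geqslant z$. If $x\geqslant z$, write $f=\varphi_xf'$ and $\pi(x)=P\cup Y$ with $Y\subseteq E$. By (W1) the contribution is the ideal $I_{f'}$, and $w(f')=w_{P\cup Y}$.

Let $J$ be the set of indices $j$ for which $w(f_j)$ has the same type as $w$, and let $u_j$ be the decorated word of $w(f_j)$. By Lemmas \ref{grobner} and \ref{words}, the ideal $I_{f'}$ equals
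\[
N(Y)=\bigl(\,c_j\mid j\in J\text{ and }u_j\text{ is a subword of }\widehat w_{P\cup Y}\,\bigr).
\]
Hence $B^f$ is the direct sum of the ideals $N(B_0)$, taken over all flags over $z$. Its face maps delete a member of the flag and act on coefficients by inclusion.

By (F)(b), the flags with normal form $\leqslant g$ span a subcomplex of $B^f$. This is the second filtration. By (F)(a) and (F)(b), its graded piece at $g$ is $C(\Gamma(g),S,N)$, where $S$ is the set of all sources of $\Gamma(g)$. Proposition \ref{estimate}, applied to the word $\widehat w$, shows that this complex has zero homology for $i<n-a-\sum_jn_j$. The same is therefore true of $B^f$ and of $B(K)(n)$. The bound now follows from Lemma \ref{bar}.

A finitely generated module has a finite filtration whose factors have the form $P_a/K$. So it has finite regularity by Lemma \ref{ses}(1).
\end{proof}

Let $M_{\geqslant r}$ be the submodule of $M$ which agrees with $M$ in degrees at least $r$ and is zero in lower degrees.

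\begin{corollary}\label{linear}
Let $M$ be a module over a word category, and let $r\geqslant\reg M$. Then $H_i(M_{\geqslant r})(n)=0$ unless $n=r+i$.
\end{corollary}

\begin{proof}
First let $T$ be a module concentrated in degree $m$. Then $B(T)(n)$ is a direct sum, over the subobjects $z$ of rank $m$, of complexes involving the flags with $x_0=z$. Filtering such a summand by normal forms gives the complexes $C(\Gamma(g),\emptyset,T(z))$. By Lemma \ref{top} we have $H_i(T)(n)=0$ unless $n=m+i$, so $\reg T\leqslant m$.

Lemma \ref{ses}(1) now gives $\reg(M/M_{\geqslant r})\leqslant r-1$, and then $\reg M_{\geqslant r}\leqslant r$. On the other hand, $B_i(M_{\geqslant r})(n)=0$ for $n<r+i$, because ranks strictly increase along a chain.
\end{proof}

In view of Theorem \ref{regular}, Lemma \ref{ses}(2) and Corollary \ref{linear}, Theorem \ref{main} will follow once we show that its three families of categories are word categories. This is done in Propositions \ref{FId}, \ref{FS} and \ref{VI}.

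\section{Applications to categories of finite sets}

In this section we treat $\FI_d$ and $\FS$. For both categories, morphisms are ordered by the lexicographic order on their words.

\subsection{Coloured injections}

Fix a set of $d\geqslant1$ colours. A morphism $m\to n$ in $\FI_d$ is an injection $[m]\to[n]$ together with a colouring of the complement of its image. In a composite, the injections are composed and each coloured point keeps its colour. The morphisms whose injections are increasing form the subcategory $\OI_d$.

\begin{proposition}\label{FId}
The category $\FI_d$ is a word category.
\end{proposition}

\begin{proof}
A subobject $x$ of $n$ is a subset $\pi(x)\subseteq[n]$ with a colouring of its complement. Let $\varphi_x$ be its representative in $\OI_d$. Let $\Sigma_a$ be the disjoint union of $[a]$ and the set of colours, and let $\langle T\rangle$ be the union of $T$ with the set of colours. The $p$-th letter of $w(f)$ is the preimage of $p$ if there is one, and the colour of $p$ otherwise.

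The word $w(\varphi_xf)$ has $w(f)$ in the positions $\pi(x)$, and has the colours of $x$ elsewhere. This gives (W1). The new positions are those with letters in $[a]$, which gives (W2). Suppose that $w(f)=w(f')_Y$ with $Y\supseteq P(w(f'))$. The letters of $w(f')$ outside $Y$ are colours. They define a subobject $x$ with $\pi(x)=Y$ and $f'=\varphi_xf$, so (W3) holds.

Finally, $\pi$ is an isomorphism from the interval $[z,\hat1]$ to the poset of subsets of $[n]$ containing $\pi(z)$. So (F) holds with a single normal form, whose graph has no arrows.
\end{proof}

For Theorem \ref{poincare} we use one further published result \cite[\S7.1]{SS2}. Over a field, every subquotient $N$ of a finitely generated $\OI_d$-module is finitely generated, and its Hilbert series $\sum_n\dim_kN(n)\,t^n$ is rational.

\begin{proof}[Proof of Theorem \ref{poincare}]
Regard a subobject $x$ of $n$ as a word with blanks in the positions $\pi(x)$ and colours elsewhere. Put
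\[
T_j(n)=\bigoplus_{x\in L_n,\ |x|=j}M(x),
\]
and place it in homological degree $n-j$. Define $\partial:T_j(n)\to T_{j+1}(n)$ as follows. If $y$ arises from $x$ by making one coloured position $p$ blank, the component $M(x)\to M(y)$ is $(-1)^b\varphi_{yx}$, where $b$ is the number of blanks before $p$. Then $\partial^2=0$.

This complex is an exact functor of $M$, and its homology in degree 0 is $H_0(M)(n)$. For $M=P_a$ it is a direct sum, over $f\in\FI_d(a,n)$, of cubes of dimension $n-a$ whose edges are isomorphisms. Such a cube is acyclic if $n>a$. As in Lemma \ref{bar}, it follows that the homology at $T_j(n)$ is $H_{n-j}(M)(n)$.

The subobjects of rank $j$ correspond to the elements of $\OI_d(j,n)$. Hence
\[
T_j(n)^*=M(j)^*\otimes k[\OI_d(j,n)].
\]
As $n$ varies this is a finitely generated $\OI_d$-module, on which morphisms act by inserting coloured letters. The transpose of $\partial$ is a sum, over $l$ and a colour $c$, of maps which replace the $l$-th blank by $c$. The accompanying sign and the map $M(j+1)^*\to M(j)^*$ depend only on $l$ and $c$. So the transpose of $\partial$ commutes with the insertion of coloured letters.

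Therefore $n\mapsto H_{n-j}(M)(n)^*$ is a subquotient of a finitely generated $\OI_d$-module, and has a rational Hilbert series $h_j(t)$. By Theorem \ref{regular} and Proposition \ref{FId}, only finitely many $h_j$ are nonzero. The Poincar\'e series is the finite sum $\sum_js^{-j}h_j(st)$.
\end{proof}

The sum in Theorem \ref{regular} cannot be replaced by a maximum.

\begin{example}
Let $k$ be a field, and let $K\subseteq P_0$ be spanned by the colourings in which some colour is repeated. In Lemma \ref{grobner} we may take the $d$ constant words of length 2. Consider the complex $T(2d)$ above for the module $P_0/K$, and its summand belonging to the word $1122\cdots dd$. This summand is a tensor product of $d$ complexes $k\hookrightarrow k^2$. Hence $H_d(P_0/K)(2d)\neq0$, and so $H_{d-1}(K)(2d)\neq0$. Thus $\reg K\geqslant d+1$, although $K$ is generated in degree 2.
\end{example}

\subsection{Surjections}

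A morphism $m\to n$ in $\FS$ is a surjection $[n]\to[m]$. The subobjects of $n$ are the set partitions of $[n]$. The rank is the number of blocks, and $x\leqslant y$ means that $y$ refines $x$.

\begin{proposition}\label{FS}
The category $\FS$ is a word category.
\end{proposition}

\begin{proof}
Let $\pi(x)$ be the set of minima of the blocks of $x$, and let $\varphi_x$ number the blocks in the order of their minima. Take $\Sigma_a=[a]$, $\langle T\rangle=T$, and $w(f)=f(1)\cdots f(n)$.

The word $w(\varphi_xf)$ carries the letter $f(l)$ throughout the $l$-th block of $x$. So it restricts to $w(f)$ on $\pi(x)$. Two such words first differ at the minimum of the first block on which they differ. This proves (W1). The new positions of a word are the first occurrences of its letters, which proves (W2). For (W3), suppose that $w(f)=w(f')_Y$ and that $Y$ contains all first occurrences. Join each $p\notin Y$ to the first occurrence of the letter $f'(p)$. The resulting partition $x$ satisfies $\pi(x)=Y$ and $f'=\varphi_xf$.

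Now fix $z$ and put $E=[n]\setminus\pi(z)$. Let $\G$ be the set of maps $g:E\to[n]$ such that $g(p)<p$ and $g(p)$ lies in the same block of $z$ as $p$. Order $\G$ lexicographically. The graph $\Gamma(g)$ has an arrow $g(p)\to p$ whenever $g(p)\in E$. For a flag $\bx$ over $z$, define $g=g(\bx)$ by
\[
g(p)=\text{the minimum of the block of $x_{j-1}$ containing $p$},\qquad p\in B_j .
\]
Then $g(p)<p$, and $g(p)$ lies in $\pi(z)$ or in an earlier layer. So $\beta(\bx)$ is a $\Gamma(g)$-partition.

The flag can be recovered from $(g,\beta)$. Indeed, consider the forest in which $p$ is joined to $g(p)$ for all $p\in B_{j+1}\cup\cdots\cup B_i$. Each of its trees lies in a block of $x_j$, and their roots are the elements of $\pi(x_j)$. So the trees are the blocks of $x_j$.

Conversely, let $\beta$ be any $\Gamma(g)$-partition, and define $x_j$ by this forest. We obtain a flag over $z$ with layers $\beta$. For $p\in B_j$ with $j\geqslant 1$, the point $g(p)$ is a root of the forest defining $x_{j-1}$. For $p\in B_0$ it lies in $\pi(z)$, since $p$ is a source. Hence the normal form of this flag is $g$, and (F)(a) holds.

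Deleting $x_j$ can change $g(p)$ only for $p\in B_{j+1}$. If $g(p)\in B_j$, the new value is $g(g(p))$, which is smaller than $g(p)$. Otherwise $g(p)\in\pi(x_{j-1})$, and the value is unchanged. This proves (F)(b).
\end{proof}

\section{Applications to categories of free modules}

Throughout this section $R$ is a finite commutative local ring with maximal ideal $\m$. Note that $\m$ is nilpotent. We first show that $\VI(R)$ is a word category, and then consider generic representations.

\subsection{Split injections}

A morphism $m\to n$ in $\VI(R)$ is a split injection $R^m\to R^n$. We view it as an $n\times m$ matrix whose reduction modulo $\m$ has rank $m$. The subobjects of $n$ are the direct summands $W\subseteq R^n$, ordered by inclusion.

Let $\pi(W)$ be the set of positions $p$ such that some vector of $W/\m W\subseteq(R/\m)^n$ has its first nonzero coordinate at $p$. The projection $W\to R^{\pi(W)}$ is an isomorphism modulo $\m$, hence an isomorphism. So for $p\in\pi(W)$ there is a unique vector $v_p(W)\in W$ with coordinate 1 at $p$ and 0 at the other pivots. Modulo $\m$ these vectors form the reduced echelon basis. In particular, the coordinates of $v_p(W)$ before $p$ lie in $\m$.

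Let $\varphi_W$ be the matrix with columns $v_p(W)$, in increasing order of $p$. Thus, if $\pi(W)=\{p_1<\cdots<p_m\}$, the matrix $\varphi=\varphi_W$ satisfies
\begin{equation}\label{echelon}
\varphi_{p_h,l}=\delta_{hl},\qquad \varphi_{p,l}\in\m\ \text{ for }p<p_l .
\end{equation}
Conversely, every matrix satisfying \eqref{echelon} is $\varphi_W$ for a summand $W$ with these pivots.

Take $\Sigma_a=R^a$, and let $\langle T\rangle$ be the sum of $\m R^a$ and the submodule generated by $T$. Let $w(f)$ be the sequence of rows $f_1,\ldots,f_n$ of $f$.

For each $s\geqslant1$, choose a total order on $R^a/\m^sR^a$ in which 0 is the least element. Given $n\times a$ matrices $f\neq f'$, let $s$ be least such that $f\not\equiv f'\pmod{\m^s}$, and let $p$ be least such that $f_p\not\equiv f'_p\pmod{\m^s}$. Put $f<f'$ if the class of $f_p$ modulo $\m^s$ is smaller than that of $f'_p$. This is the lexicographic order on the list of all rows modulo $\m$, followed by all rows modulo $\m^2$, and so on. It is therefore a total order, and we call it the \emph{layered order}. For $a=1$ it is an order on column vectors.

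The ordinary lexicographic order would not satisfy (W1).

\begin{example}
Let $R=\mathbb Z/4$, ordered by $0<1<2<3$, and let
\[
\varphi=\begin{pmatrix}0&2\\1&0\\0&1\end{pmatrix},\qquad f=\begin{pmatrix}1\\1\end{pmatrix},\qquad f'=\begin{pmatrix}3\\0\end{pmatrix}.
\]
The matrix $\varphi$ satisfies \eqref{echelon} with pivots 2 and 3. Lexicographically $f$ precedes $f'$, but $\varphi f=(2,1,1)^T$ comes after $\varphi f'=(0,3,0)^T$.
\end{example}

\begin{proposition}\label{VI}
With the layered order, $\VI(R)$ is a word category.
\end{proposition}

\begin{proof}
(W1). Let $\varphi$ satisfy \eqref{echelon}. Row $p_l$ of $\varphi f$ is $f_l$, so $w(\varphi f)_{\pi(W)}=w(f)$. Suppose that $f$ and $f'$ first differ modulo $\m^s$ and in row $l$. Put $\delta=f-f'$. All entries of $\delta$ lie in $\m^{s-1}$, and those in the rows before $l$ lie in $\m^s$. So $\varphi\delta\equiv0\pmod{\m^{s-1}}$.

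For $p<p_l$, row $p$ of $\varphi\delta$ is $\sum_h\varphi_{p,h}\delta_h$. The terms with $h<l$ vanish modulo $\m^s$. So do those with $h\geqslant l$, because then $\varphi_{p,h}\in\m$. Hence $\varphi f$ and $\varphi f'$ first differ modulo $\m^s$ and in row $p_l$, where their rows are $f_l$ and $f'_l$. Thus the order is preserved.

(W2). Position $p$ is new if and only if, modulo $\m$, row $p$ of $f$ is not a combination of the earlier rows. Equivalently, some combination of the columns of $f$ has its first nonzero coordinate modulo $\m$ at $p$.

(W3). Suppose that $w(f)=w(f')_Y$, where $Y=\{p_1<\cdots<p_m\}$ contains $P(w(f'))$. The rows of $f$ generate $R^a$, since $f$ is split injective. For $p\notin Y$, the proof of Lemma \ref{words}(1) therefore gives
\[
f'_p\in\langle f_l\mid p_l<p\rangle=\sum_{p_l<p}Rf_l+\sum_{l=1}^m\m f_l .
\]
So $f'_p=\sum_l\varphi_{p,l}f_l$ with $\varphi_{p,l}\in\m$ whenever $p<p_l$. Together with $\varphi_{p_h,l}=\delta_{hl}$, this defines a matrix satisfying \eqref{echelon}, and $f'=\varphi f$.

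(F). Let $z$ be a summand $U$, and put $E=[n]\setminus\pi(U)$. Then $R^n=U\oplus R^E$. The map $W\mapsto W\cap R^E$ is a poset isomorphism from the summands containing $U$ to the summands of $R^E$. The disjoint sets $\pi(U)$ and $\pi(W\cap R^E)$ lie in $\pi(W)$, and by counting they exhaust it. So we may regard a flag over $z$ as a chain $W_0\subsetneq\cdots\subsetneq W_i=R^E$ of summands, with $\pi(W_j)=B_0\cup\cdots\cup B_j$.

Let $\G$ be the set of $E\times E$ matrices $g=(g_{cb})$ with $g_{bb}=1$ and with $g_{cb}\in\m$ for $c<b$. Write $g_b$ for column $b$. Order $\G$ lexicographically by columns, comparing columns in the layered order. The graph $\Gamma(g)$ has an arrow $b\to c$ whenever $c\neq b$ and $g_{cb}\neq0$. Define the normal form of a flag by
\[
g_b=v_b(W_j),\qquad b\in B_j .
\]
Apart from its entry at $b$, this column vanishes on $B_0\cup\cdots\cup B_j$. So $\beta$ is a $\Gamma(g)$-partition.

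Modulo $\m$, every $g\in\G$ is lower triangular with ones on the diagonal. Hence any set of its columns spans a summand, whose pivots are the indices of these columns. It follows that $W_j$ is spanned by the $g_b$ with $b\in B_0\cup\cdots\cup B_j$, so $(g,\beta)$ determines the flag. Conversely, let $\beta$ be any $\Gamma(g)$-partition, and define $W_j$ as this span. For $b\in B_j$, the column $g_b$ has the properties which characterize $v_b(W_j)$. This proves (F)(a).

Deleting $W_j$ affects only the columns $g_b$ with $b\in B_j$. They are replaced by
\[
g'_b=v_b(W_{j+1})=g_b-\sum_{c\in B_{j+1}}g_{cb}\,g_c .
\]
If there is no arrow from $b$ to $B_{j+1}$, then $g'_b=g_b$. Otherwise, let $s\geqslant0$ be greatest such that $g_{cb}\in\m^s$ for all $c\in B_{j+1}$, and let $c_0\in B_{j+1}$ be least with $g_{c_0b}\notin\m^{s+1}$. Then $g'_b\equiv g_b\pmod{\m^s}$.

At a position before $c_0$, each term $g_{cb}g_c$ has its entry in $\m^{s+1}$. For $c<c_0$ this holds because $g_{cb}\in\m^{s+1}$, and for $c\geqslant c_0$ because the entry of $g_c$ lies in $\m$. At position $c_0$ the entry of $g'_b$ is 0, while that of $g_b$ is nonzero modulo $\m^{s+1}$. Thus $g'_b<g_b$ in the layered order, and (F)(b) follows.
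\end{proof}

This completes the proof of Theorem \ref{main}.

\subsection{Generic representations}

Now let $R=\Fq$. Restricting a generic representation to injective maps gives a $\VI(\Fq)$-module, and restriction is exact. Sorting linear maps by their kernels, we obtain
\begin{equation}\label{restrict}
Q_m|_{\VI}\cong\bigoplus_{U\subseteq\Fq^m}P_{m-\dim U}.
\end{equation}
In particular, $Q_m|_{\VI}$ is finitely generated and has regularity at most $m$.

\begin{proof}[Proof of Theorem \ref{generic}]
By \eqref{restrict}, the module $F|_{\VI}$ is finitely generated. By Theorem \ref{main} there is an integer $r$ with $\reg F|_{\VI}\leqslant r$. Then $F$ is generated by its values in dimensions at most $r$. So there is a surjection $Q\to F$ in which $Q$ is a finite sum of functors $Q_m$ with $m\leqslant r$. The kernel has finitely generated values. By \eqref{restrict} and Lemma \ref{ses}(1), its restriction to $\VI$ has regularity at most $r+1$. Repeating the argument proves (1).

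For (2), evaluate this resolution at $\Fq^n$, and put $\Lambda=k[M_n(\Fq)]$. If $m\leqslant n$, then $Q_m(\Fq^n)\cong\Lambda e$ for an idempotent matrix $e$ of rank $m$. This is a projective $\Lambda$-module, and evaluation gives
\[
\Hom(Q_m,G)=G(\Fq^m)\cong e\,G(\Fq^n)=\Hom_\Lambda\bigl(Q_m(\Fq^n),G(\Fq^n)\bigr).
\]
When $n\geqslant r+i+1$, this applies to all summands of the terms of index $0,\ldots,i+1$. These terms compute both extension groups in degree $i$, and the conclusion follows.
\end{proof}

The slope one in Theorem \ref{main} cannot be lowered.

\begin{example}
Let $k\neq0$, and let $T$ be the $\VI(\Fq)$-module which is $k$ in degree 0 and zero elsewhere. For $n\geqslant2$, the complex $B(T)(n)$ is a shift of the augmented chain complex of the Tits building of $\Fq^n$. Hence $H_n(T)(n)$ is the Steinberg module, which is nonzero. So in every free resolution of $T$, the $n$-th term has a generator of degree $n$.
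\end{example}

\end{document}
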